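\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dn}{\mathrm{d}}
\newcommand{\ds}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sgn}{sgn}

\title{Cauchy fluctuations in supercritical 2D stochastic heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
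We determine the white-noise limit of a class of nonlinear 2D stochastic heat equations, discretized in space, when the logarithmically attenuated coupling is supercritical. The nonlinearity $\sigma$ is positive, and $\sigma^2$ agrees with a quadratic up to a sublinear error. Without any rescaling, the solution converges to a Cauchy white noise. The limit is independent of the driving noise, and its law depends on neither the initial data nor the coupling. Its scale is the positive part of an explicit logarithmic integral of $\sigma$. The supercritical phase thus contains a second transition: when the integral is nonpositive, the limit is constant, although the noise is uniformly elliptic. At and above criticality, we also identify the pointwise statistics and show that the macroscopic statistics depend on $\sigma$ through only two numbers.
\end{abstract}

\section{Introduction}

We consider the scalar semilinear stochastic heat equation
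\begin{equation}\label{eq:SHE}
\dn u^\rho_t(x)=\frac12\Delta_\rho u^\rho_t(x)\ds t+\beta\gamma_\rho\,\sigma\big(u^\rho_t(x)\big)\ds W^\rho_t(x),\qquad t>0,\ x\in\sqrt\rho\,\Z^2,
\end{equation}
as the mesh $\sqrt\rho$ tends to zero. Here $\Delta_\rho$ is the five-point Laplacian, and $\dn W^\rho_t(x)$ is the average of a fixed spacetime white noise $\dn W$ over the cell $x+[0,\sqrt\rho)^2$. We extend $u^\rho_t$ to $\R^2$ as a constant on each cell. The noise is attenuated by
\[
\gamma_\rho\coloneqq\Big[\frac{4\pi}{\log(1+1/\rho)}\Big]^{1/2}.
\]
The nonlinearity $\sigma$ is Lipschitz and has slope one at infinity, so $\beta$ measures the coupling.

For $\sigma(b)=b$ there is a phase transition at $\beta=1$ \cite{BC98,CSZ17}, and the critical limit is the stochastic heat flow \cite{CSZ23}. The nonlinear theory, which has been developed for mollified noise, concerns subcritical couplings. Dunlap and Gu \cite{DGu22} and Dunlap and Graham \cite{DGa} described the pointwise statistics through the renormalization flow
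\begin{equation}\label{eq:flow}
\partial_qH_q(b)=\frac12H_q(b)H_q''(b),\qquad H_0=\sigma^2,
\end{equation}
and the associated diffusion in the scale variable,
\begin{equation}\label{eq:Z}
\dn Z^{q,b}_s=H_{q-s}(Z^{q,b}_s)^{1/2}\ds\mathsf B_s\quad(0\le s\le q),\qquad Z^{q,b}_0=b.
\end{equation}
Together these form a forward-backward SDE. Let $\mu_{q,b}$ be the law of $Z_q^{q,b}$. In the subcritical regime, the value of the solution at a point converges in law to $\mu_{\beta^2,b}$, where $b$ is the value of the deterministic heat flow. Spatial averages follow the heat flow, with Edwards--Wilkinson fluctuations of order $\gamma_\rho$. This was proved for small coupling by Tao \cite{Tao24}, and in the whole $L^2$-subcritical regime by Dunlap and Graham \cite{DGb}. Related pointwise results hold for long-range noise \cite{DHL25,CD26}.

The flow \eqref{eq:flow} blows up at $q=1$, and the $L^2$ methods of these works stop there. To our knowledge, earlier limit theorems for $\beta>1$ all concern linear equations. In the multiplicative case there is local extinction \cite{CSZ17,BCT25}, along with sharp estimates on the free energy \cite{BL17,BCT25,BN26}. The closest work to ours is by Dunlap and Mukherjee \cite{DM24}, who added an independent additive noise to the multiplicative equation. For $\beta\ge1$, they showed that convex combinations of finitely many point values are asymptotically Cauchy. Their argument uses linearity. They left open the behavior of nonlinear equations and the behavior at the level of the field.

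In this paper we find the supercritical limit of the field for the following nonlinearities.

\begin{definition}
A Lipschitz function $\sigma\colon\R\to(0,\infty)$ is \emph{admissible} if, for some $a\in\R$ and $\theta\in(0,1)$,
\[
\sigma(b)^2=(b-a)^2+O(|b|^\theta)\qquad\text{as }|b|\to\infty.
\]
We then define
\begin{equation}\label{eq:c}
c\coloneqq\max\Big\{0,\ \frac1\pi\int_\R\log\frac{\sigma(b)}{|b-a|}\ds b\Big\}.
\end{equation}
\end{definition}

No bound is placed on $\Lip\sigma$. Throughout the paper, $\sigma$ is admissible and the initial data $u_0^\rho$ are deterministic and bounded uniformly in $\rho$. The coupling $\beta=\beta_\rho$ may depend on $\rho$, and it converges to some $\beta_0\in[1,\infty)$. A \emph{standard Cauchy white noise} is a random distribution $\mathcal C$ on $\R^2$ such that $\E e^{i\mathcal C(\phi)}=e^{-\|\phi\|_{L^1}}$ for all test functions $\phi$.

\begin{theorem}\label{thm:main}
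Let $\beta_0>1$. For all $0<t_1<\dots<t_n$ and $\phi_1,\dots,\phi_n\in C_{\mathrm c}^\infty(\R^2)$, as $\rho\to0$,
\[
\Big(\int_{\R^2}[u^\rho_{t_j}(x)-a]\,\phi_j(x)\ds x\Big)_{j=1}^n\Longrightarrow\big(c\,\mathcal C_j(\phi_j)\big)_{j=1}^n,
\]
where $\mathcal C_1,\dots,\mathcal C_n$ are independent standard Cauchy white noises. The convergence holds jointly with $W$, and the $\mathcal C_j$ are independent of $W$.
\end{theorem}

Thus, as the coupling crosses $1$, small Gaussian fluctuations give way to $1$-stable fluctuations of order one, provided $c>0$. The subcritical fluctuations in \cite{DGb} have a component measurable with respect to $W$, and no such component survives here. For example, $\sigma(b)=\max\{|b|,1\}$ gives $c=2/\pi$. The family
\[
\sigma(b)=\frac{b^2+1}{\sqrt{b^2+\lambda^2}},\quad\lambda>0,\qquad\text{gives}\qquad c=\max\{0,2-\lambda\}.
\]
So there is a further transition within the supercritical phase. For $\lambda\ge2$, all macroscopic averages converge to the constant $a$, whatever the initial data, even though $\sigma$ is bounded away from zero.

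The pointwise values remain random on both sides of this second transition. They are described by the diffusion \eqref{eq:Z}, entering from the scale at which its coefficient blows up.

\begin{theorem}\label{thm:pointwise}
The weak limit $\nu\coloneqq\lim_{q\uparrow1}\mu_{q,b}$ exists, does not depend on $b$, and is not a point mass. If $\beta_0\ge1$, then for all distinct points $(t_1,x_1),\dots,(t_n,x_n)$ of $(0,\infty)\times\R^2$, the law of $(u^\rho_{t_j}(x_j))_{j=1}^n$ converges weakly to $\nu^{\otimes n}$ as $\rho\to0$.
\end{theorem}

We now explain the origin of \eqref{eq:c}, taking $a=0$ and $g(b)\coloneqq\sigma(b)^2-b^2$. If $g$ is a nonnegative constant, then \eqref{eq:SHE} agrees in law with a lattice version of the linear equation of \cite{DM24}. This equation is exactly dual to the parabolic Anderson model. The total mass of the dual process is a time-changed Brownian motion, and in the supercritical regime it is run until it hits zero. As observed in \cite{DM24}, this hitting time produces the Cauchy law.

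For general $\sigma$, the duality has an error term, which is an average of $g\circ u$. Although $u$ has no useful moment bounds of order one or higher, the duality itself yields a weak $L^1$ bound for all times. This allows us to restart the equation a subcritical time before any given instant. It follows that the relevant averages of $g\circ u$ concentrate at a constant, which is determined by the blow-up profile of \eqref{eq:flow}. Finally, \eqref{eq:flow} is a conservation law for $\log H$. The quantity $\int\log[(1-q)H_q(b)/b^2]\ds b$ does not depend on $q$, and it selects the profile $b^2+c^2$. When it is negative, no such profile has the right value, and the deficit concentrates at $b=0$. This accounts for the positive part in \eqref{eq:c}.

The reduction to constant $g$ does not require $\beta_0>1$. It gives the following universality result, which includes the critical window.

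\begin{theorem}\label{thm:universal}
Let $\beta_0\ge1$. Let $v^\rho$ solve \eqref{eq:SHE} with the same initial data and with $\sigma(b)$ replaced by $\sqrt{(b-a)^2+c^2}$. For all $t>0$ and $\phi\in C_{\mathrm c}^\infty(\R^2)$, the random variables $\int u^\rho_t\phi$ are tight, and
\[
\E\exp\Big(i\int u_t^\rho\phi\Big)-\E\exp\Big(i\int v_t^\rho\phi\Big)\to0\qquad\text{as }\rho\to0.
\]
\end{theorem}

We point out two limitations. The duality uses the independence of the noise at distinct sites, and we do not treat mollified noise. Also, admissibility is stronger than $\sigma(b)\sim|b|$. For $\sigma(b)=1+|b|$ the integral in \eqref{eq:c} diverges, and we make no claim in that case.

\section{Duality}

After subtracting $a$ from the solution, we may assume that $a=0$. Then $|g(b)|\le C\br b^\theta$, where $\br b\coloneqq(1+b^2)^{1/2}$. We set $\eps\coloneqq\beta\gamma_\rho$ and pass to lattice units. The field $u_t(x)\coloneqq u^\rho_{\rho t}(\sqrt\rho\,x)$ solves
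\begin{equation}\label{eq:lattice}
\dn u_t(x)=\frac12\Delta u_t(x)\ds t+\eps\sigma\big(u_t(x)\big)\ds B_t(x),\qquad x\in\Z^2,\qquad\|u_0\|_\infty\le L,
\end{equation}
where the $B(x)$ are independent standard Brownian motions. The solution is unique, and for fixed $\eps$ its moments are bounded uniformly in space and locally uniformly in time; see \cite{SS80} for background. Let $\F_t$ be generated by $W$ up to time $\rho t$. We write $|x|$ for the maximum norm on $\Z^2$, $\|\cdot\|_\alpha$ for the norm of $\ell^\alpha(\Z^2)$, and $\br{u,f}\coloneqq\sum_xu(x)f(x)$. Constants $C$ may depend on $\sigma$, $L$, and any parameters declared to be fixed, but never on $\rho$.

Let $P_r\coloneqq e^{r\Delta/2}$, with kernel $p_r$ and associated random walk $X$. We use the standard estimates
\begin{equation}\label{eq:kernel}
p_r(x)\le\frac{C}{1+r},\qquad p_{2r}(0)=\frac1{4\pi r}+O(r^{-2}),\qquad\|p_r(\cdot+x)-p_r\|_1\le\frac{C|x|}{\sqrt r}.
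\end{equation}
For $T\ge1$ and $r\le T$, we also have $p_T(x)\le CT^{-1}e^{-|x|/\sqrt T}$ and $\sum_xp_r(x)e^{2|x|/\sqrt T}\le C$. Define
\[
k(r)\coloneqq\eps^2p_{2r}(0),\qquad\pi_r\coloneqq\frac{p_r^2}{p_{2r}(0)},\qquad\sq(t)\coloneqq\int_0^tk(r)\ds r,\qquad\sT\coloneqq\sq^{-1}.
\]
Then $\pi_r$ is a probability vector and $\pi_r\le Cp_r$. For fixed $q>0$,
\begin{equation}\label{eq:scales}
\sT(q)=\rho^{-q/\beta_0^2+o(1)},\qquad\text{while}\qquad\eps=\rho^{o(1)}.
\end{equation}

Two elementary inequalities will recur. If $\alpha\ge2$ and $M$ is a continuous $L^\alpha$ martingale with absolutely continuous bracket, then It\^o's formula and H\"older's inequality give
\begin{equation}\label{eq:Ito-moment}
\|M_t\|_{L^\alpha}^2\le\|M_0\|_{L^\alpha}^2+(\alpha-1)\int_0^t\Big\|\frac{\dn[M]_r}{\dn r}\Big\|_{L^{\alpha/2}}\ds r.
\end{equation}
Next, suppose that $0\le\tilde k(r)\le C\eps^2/r$ on $(0,T]$ and that $\int_0^T\tilde k\le\tilde q$ for a fixed $\tilde q<1$. Among $j$ increments with sum $r$, one is at least $r/j$. So the convolution powers in time satisfy
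\begin{equation}\label{eq:renewal}
\sum_{j\ge1}\tilde k^{*j}(r)\le\frac{C\eps^2}r\sum_{j\ge1}j^2\tilde q^{\,j-1}\le\frac{C\eps^2}{r}\qquad\text{for }0<r\le T.
\end{equation}

\begin{lemma}\label{lem:basic}
Fix $q\in(0,1)$ and $\alpha>2$ with $(\alpha-1)q<1$.
\begin{enumerate}
\item[(i)] If $u$ and $\tilde u$ solve the equation in \eqref{eq:lattice} after time $s$, then for all $t\ge s$,
\[
\E\big[|u_t-\tilde u_t|(x)\bigm|\F_s\big]\le P_{t-s}|u_s-\tilde u_s|(x).
\]
\item[(ii)] We have $\|u_t(x)\|_{L^\alpha}\le C$ for all $x$ and all $t\le\sT(q)$.
\item[(iii)] Let $s\le t\le\sT(q)$ and $R\ge1$. Then $u_t(x)$ lies within $L^1$ distance $C(t-s)/R^2$ of a random variable determined by $\F_s$ and by the increments on $[s,t]$ of the $B(y)$ with $|y-x|\le R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=u-\tilde u$. Since $\dn[w(x)]_t\le C w_t(x)^2\ds t$, the local time of $w(x)$ at zero vanishes. Moreover $\sgn(w)\Delta w\le\Delta|w|$. By Tanaka's formula, $\E[|w_t|\mathbf 1_E]$ is a subsolution of the heat equation for each $E\in\F_s$. This proves (i).

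For (ii), choose $\eta>0$ with $(\alpha-1)(1+\eta)q<1$, and note that $\sigma(b)^2\le(1+\eta)b^2+C$. Let $m$ be the supremum of $\|u_t(x)\|_{L^\alpha}^2$ over $x$ and $t\le\sT(q)$. Applying \eqref{eq:Ito-moment} to $r\mapsto P_{t-r}u_r(x)$ gives $m\le L^2+(\alpha-1)q[(1+\eta)m+C]$.

For (iii), let $\tilde u$ start from $u_s$, solve the equation in the box $|y-x|\le R$, and vanish outside it. As above, $\E|u-\tilde u|$ is a subsolution in the box. It vanishes there at time $s$, and it is bounded outside by (ii). Its value at $(t,x)$ is therefore at most $C$ times the probability that the walk leaves the box within time $t-s$. Doob's inequality finishes the proof.
\end{proof}

The dual process is the parabolic Anderson model
\begin{equation}\label{eq:dual}
\dn f_r(x)=\frac12\Delta f_r(x)\ds r+\eps f_r(x)\ds\tilde B_r(x),\qquad Q_r\coloneqq\eps^2\int_0^r\|f_s\|_2^2\ds s,
\end{equation}
where $\tilde B$ is a copy of $B$ independent of $W$. The datum $f_0$ may change sign. It may also be random, provided it is independent of both noises and $\E\|f_0\|_1+\E\|f_0\|_2^2<\infty$. By the Feynman--Kac formula, $|f|$ is dominated by the solution started from $|f_0|$. Both $\E\|f_r\|_1$ and $\E\|f_r\|_2^2$ are locally bounded in $r$.

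\begin{lemma}\label{lem:mass}
Let $f_0\in\ell^1$ be deterministic. Then $\|f_r\|_1$ is a continuous supermartingale, and for $\kappa>0$,
\begin{equation}\label{eq:mass}
0\le\E e^{-\kappa\|f_r\|_1-\kappa^2Q_r/2}-e^{-\kappa\|f_0\|_1}\le\kappa\big(\|f_0\|_1-\|P_rf_0\|_1\big).
\end{equation}
In particular,
\begin{equation}\label{eq:clock}
\frac{\kappa^2}2\,\E\int_0^\infty e^{-\kappa^2Q_r/2}\ds Q_r=\E\big[1-e^{-\kappa^2Q_\infty/2}\big]\le\kappa\|f_0\|_1.
\end{equation}
If $N\ge\|f_0\|_1$ and $\zeta\coloneqq\inf\{r:\|f_r\|_1\ge N\}$, then $\P(\zeta<\infty)\le\|f_0\|_1/N$ and $\E Q_\zeta\le3N^2$.
\end{lemma}

\begin{proof}
We apply Tanaka's formula at each site, again without local time, and sum. This yields $\|f_r\|_1=\|f_0\|_1+M_r-\Gamma_r$, where $M$ is a continuous martingale with $[M]=Q$, and $\Gamma_r\coloneqq-\frac12\int_0^r\br{\sgn f_s,\Delta f_s}\ds s$ is nondecreasing. By Jensen's inequality,
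\[
\E\Gamma_r=\|f_0\|_1-\E\|f_r\|_1\le\|f_0\|_1-\|P_rf_0\|_1.
\]
The process $\mathcal M_r\coloneqq e^{-\kappa\|f_r\|_1-\kappa^2Q_r/2}$ takes values in $[0,1]$ and has drift $\kappa\mathcal M_r\ds\Gamma_r$. This proves \eqref{eq:mass}, and \eqref{eq:clock} follows from its lower bound. The bound on $\P(\zeta<\infty)$ is the maximal inequality. Finally, It\^o's formula for $\|f_{r\wedge\zeta}\|_1^2$ gives $\E Q_\zeta\le N^2+2N\,\E\Gamma_\infty\le3N^2$.
\end{proof}

The next identity is a Fourier version of the self-duality of the parabolic Anderson model \cite{CKP00}, with an error term as in \cite[Section~4.4]{EK86}.

\begin{proposition}\label{prop:duality}
Let $0\le s\le t$ and $\kappa\ge0$, and let $F$ be bounded and $\F_s$-measurable. Then
\begin{align*}
\E\big[Fe^{i\br{u_t,f_0}}\big]&=\E\big[Fe^{i\br{u_s,f_{t-s}}-\kappa^2Q_{t-s}/2}\big]\\
&\quad-\frac{\eps^2}2\int_0^{t-s}\E\Big[Fe^{i\br{u_{t-r},f_r}-\kappa^2Q_r/2}\,\br{g\circ u_{t-r}-\kappa^2,f_r^2}\Big]\ds r.
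\end{align*}
\end{proposition}

\begin{proof}
For $\tau\ge s$ and $r\ge0$, let $\Theta\coloneqq Fe^{i\br{u_\tau,f_r}-\kappa^2Q_r/2}$ and $\Phi(\tau,r)\coloneqq\E\Theta$. We condition on one of the two independent processes and apply It\^o's formula to the other:
\begin{align*}
\partial_\tau\Phi&=\tfrac12\E\big[\Theta\big(i\br{\Delta u_\tau,f_r}-\eps^2\br{\sigma^2\circ u_\tau,f_r^2}\big)\big],\\
\partial_r\Phi&=\tfrac12\E\big[\Theta\big(i\br{u_\tau,\Delta f_r}-\eps^2\br{u_\tau^2+\kappa^2,f_r^2}\big)\big].
\end{align*}
By independence and the moment bounds at fixed $\eps$, all sums converge absolutely in $L^1$, the stochastic integrals have mean zero, and these derivatives are continuous. Now integrate the derivative of $r\mapsto\Phi(t-r,r)$.
\end{proof}

The first consequence is a pair of bounds that hold for arbitrarily large times.

\begin{proposition}\label{prop:apriori}
There is a constant $C_\sigma$, depending only on $\sigma$, such that for all $t\ge0$, $R>0$, and $\varphi\in\ell^1$,
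\begin{equation}\label{eq:weakL1}
\P\big(|\br{u_t,\varphi}|>R\big)\le\frac{C_\sigma(1+L)\|\varphi\|_1}R.
\end{equation}
Moreover, fix $q\in(0,1)$ and let $T=\sT(q)$. For small $\eps$ and all $t\ge T$, $x\in\Z^2$, and $R\ge1$,
\begin{equation}\label{eq:localL2}
\P\big(P_T(u_t^2)(x)>R^2\big)\le C/R.
\end{equation}
\end{proposition}

\begin{proof}
Take a time horizon $t_*<\infty$ and let $\kappa^2\coloneqq1+\sup_{t\le t_*,\,x}\E|g(u_t(x))|<\infty$. We use Proposition~\ref{prop:duality} with $s=0$ and $F=1$. Since $u$ and $f$ are independent, the error term is at most $\kappa^2\,\E\int_0^te^{-\kappa^2Q_r/2}\ds Q_r$. Hence, for $t\le t_*$,
\begin{equation}\label{eq:char}
\big|1-\E e^{i\br{u_t,f_0}}\big|\le L\,\E\|f_t\|_1+3\,\E\big[1-e^{-\kappa^2Q_t/2}\big]\le(L+3\kappa)\,\E\|f_0\|_1,
\end{equation}
by Lemma~\ref{lem:mass}. Every real random variable $Y$ satisfies $\P(|Y|>R)\le\frac R2\int_{-2/R}^{2/R}|1-\E e^{i\lambda Y}|\ds\lambda$. Taking $f_0=\lambda\varphi$, we get
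\[
\P\big(|\br{u_t,\varphi}|>R\big)\le2(L+3\kappa)\|\varphi\|_1/R.
\]
Let $\varphi$ be a point mass and recall that $\theta<1$. We obtain $\kappa^2\le C_\sigma(1+L+\kappa)^\theta$. Hence $\kappa\le C_\sigma(1+L)$ after enlarging $C_\sigma$. This bound does not involve $t_*$, so \eqref{eq:weakL1} follows.

For \eqref{eq:localL2}, we apply Lemma~\ref{lem:mass} from time $T$ onward in the middle expression of \eqref{eq:char}. For $t\ge T$, this gives
\begin{equation}\label{eq:char2}
\big|1-\E e^{i\br{u_t,f_0}}\big|\le C\big(\E Q_T+\E\|f_T\|_1\big).
\end{equation}
We choose $f_0(y)=R^{-1}p_T(x-y)^{1/2}\xi_y$, where the $\xi_y$ are independent standard Gaussians. The left side of \eqref{eq:char2} is then $\E[1-\exp(-P_T(u_t^2)(x)/2R^2)]$. So it suffices to bound the right side by $C/R$.

The function $m_r\coloneqq\E f_r^2$ solves
\[
m_r=\eps^{-2}k(r)\,\pi_r*m_0+\int_0^rk(r-s)\,\pi_{r-s}*m_s\ds s.
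\]
Let $w(y)\coloneqq e^{-|x-y|/\sqrt T}$, so that $m_0\le CR^{-2}T^{-1}w$. Since $\pi_r\le Cp_r$, the Cauchy--Schwarz inequality gives $\pi_r*w\le(1+C\sqrt{r/T})w$ for $r\le T$. The kernel $\tilde k(r)\coloneqq(1+C\sqrt{r/T})k(r)$ has integral at most $q+C\eps^2$ over $[0,T]$, and iteration yields
\[
m_r\le CR^{-2}T^{-1}\eps^{-2}\,w\sum_{j\ge1}\tilde k^{*j}(r).
\]
Because $\|w\|_1+\|w^{1/2}\|_1\le CT$, we get $\E Q_T\le CR^{-2}$. By \eqref{eq:renewal}, we also get $\E\|f_T\|_1\le\|m_T^{1/2}\|_1\le C/R$.
\end{proof}

\section{The renormalization flow}

We use the following result of Dunlap and Graham \cite{DGc}. Suppose that $\sigma$ is Lipschitz and that $K^{-1}\br b^2\le\sigma(b)^2\le\lambda b^2+K$ for some $K,\lambda>0$. Then \eqref{eq:flow} has a unique solution on $[0,1/\lambda)$ with quadratic growth such that, for each $q_*<1/\lambda$,
\begin{equation}\label{eq:PDE-facts}
\int_0^{q_*}\|H_q''\|_{L^\infty}\ds q<\infty\qquad\text{and}\qquad\sup_{q\le q_*}\Lip\sqrt{H_q}<\infty.
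\end{equation}
For $q>0$ this solution is positive and smooth, and $\|H_q''\|_{L^\infty}$ is locally bounded in $q$.

For admissible $\sigma$ any $\lambda>1$ is allowed, so $H$ exists on $[0,1)$. Since $\partial_q\log H=H''/2$, we have $H_q(b)\asymp\br b^2$ for $q\le q_*<1$. For the same reason, $H_q/H_{q'}\to1$ uniformly as $|q-q'|\to0$ in this range.

We first connect the lattice equation to \eqref{eq:Z} over subcritical times. For mollified noise, this is the one-point theorem of \cite{DGu22,DGa}. We include a proof for the lattice, which follows the same martingale across scales.

\begin{proposition}\label{prop:sub}
Fix $q\in(0,1)$ and let $T=\sT(q)$. As $\eps\to0$, the Wasserstein-$2$ distance between the law of $u_T(x)$ and $\mu_{q,P_Tu_0(x)}$ tends to zero, uniformly in $x$ and in $\|u_0\|_\infty\le L$.
\end{proposition}

\begin{proof}
For $s+r\le T$, set
\[
U_{s,r}\coloneqq P_ru_s,\qquad A_{s,r}\coloneqq\pi_r*(\sigma^2\circ u_s),\qquad D_{s,r}\coloneqq A_{s,r}-H_{\sq(r)}\circ U_{s,r}.
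\]
As $r$ decreases, $U_{t-r,r}(x)$ is a martingale whose bracket has density $A_{t-r,r}(x)$ with respect to $\dn\sq(r)$. Let $K\coloneqq1/\eps$, and note that $\eps^2\log K\to0$. Define
\[
d(r)\coloneqq\sup\{\E|D_{s,r}(x)|:x\in\Z^2,\ Kr\le s\le T-r\},
\]
with $\sup\emptyset=0$. Lemma~\ref{lem:basic}(ii) shows that $\E|D_{s,r}(x)|\le C$ whenever $s+r\le T$. We claim that, uniformly in $K^2\le r\le T$,
\begin{equation}\label{eq:Gronwall}
d(r)\le o(1)+\frac12\int_0^r\|H''_{\sq(\tau)}\|_{L^\infty}\,d(\tau)\ds\sq(\tau).
\end{equation}
Take $s$ and $x$ as in the definition of $d(r)$, and put $r'\coloneqq r/K$ and $s'\coloneqq s-r'$. We make three successive replacements in the average $A_{s,r}(x)=\sum_y\pi_r(x-y)\sigma^2(u_s(y))$.

First, we replace $\sigma^2(u_s(y))$ by its conditional expectation given $\F_{s'}$. By Lemma~\ref{lem:basic}(ii), truncating $\sigma^2$ at height $N$ costs at most $CN^{1-\alpha/2}$ in $L^1$. The truncated function is Lipschitz. By Lemma~\ref{lem:basic}(iii) on $[s',s]$ with $R=K^{-1/4}\sqrt r$, localizing $u_s(y)$ then costs at most $C_NK^{-1/2}$. The localized variables are conditionally independent at distances above $2R$, and $\pi_r\le C/r$. So their weighted average has conditional variance at most $CN^2R^2/r=CN^2K^{-1/2}$. Letting $\eps\to0$ and then $N\to\infty$, we see that this replacement costs $o(1)$ in $L^1$.

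Second, we replace the conditional expectation by $H_{\sq(r')}(U_{s',r'}(y))$. By It\^o's formula and \eqref{eq:flow}, their difference is
\[
\frac12\,\E\Big[\int_0^{r'}H''_{\sq(\tau)}\big(U_{s-\tau,\tau}(y)\big)D_{s-\tau,\tau}(y)\ds\sq(\tau)\Bigm|\F_{s'}\Big].
\]
Here $s-\tau\ge K\tau$, so the $L^1$ norm is bounded by the integral term in \eqref{eq:Gronwall}.

Third, we replace $H_{\sq(r')}(U_{s',r'}(y))$ by $H_{\sq(r)}(U_{s,r}(x))$. Let $s_0\coloneqq s-Kr\ge0$. The martingale increments
\[
U_{s',r'}(y)-P_{Kr}u_{s_0}(y)\qquad\text{and}\qquad U_{s,r}(x)-P_{(K+1)r}u_{s_0}(x)
\]
have variance at most $C\eps^2\log K$. By \eqref{eq:kernel},
\[
\|P_{Kr}u_{s_0}(y)-P_{(K+1)r}u_{s_0}(x)\|_{L^2}\le\frac{C(|x-y|+\sqrt r)}{\sqrt{Kr}},
\]
and the average of this bound against $\pi_r(x-y)$ is at most $CK^{-1/2}$. Also $\sq(r)-\sq(r')\le C\eps^2\log K$. By the continuity properties of $H$ stated above, this replacement costs $o(1)$ as well. We have proved \eqref{eq:Gronwall}.

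Since $\sq(K^2)\to0$, the range $\tau\le K^2$ contributes $o(1)$ to \eqref{eq:Gronwall}. Gr\"onwall's inequality and \eqref{eq:PDE-facts} now give $\sup_{K^2\le r\le T}d(r)\to0$. Because $\sq(T)-\sq(T/(K+1))\to0$, it follows that
\begin{equation}\label{eq:D-small}
\int_0^T\E|D_{T-r,r}(x)|\ds\sq(r)\to0.
\end{equation}
Finally, parametrize $U_{T-r,r}(x)$ by $q-\sq(r)\in[0,q]$. It becomes a stochastic integral of $A^{1/2}$ against a Brownian motion $\mathsf B$, starting at $b=P_Tu_0(x)$ and ending at $u_T(x)$. Drive \eqref{eq:Z} by the same $\mathsf B$. We have $|A^{1/2}-(H\circ U)^{1/2}|^2\le|D|$, and $\sqrt H$ is uniformly Lipschitz. So \eqref{eq:D-small} and Gr\"onwall's inequality give $\E|u_T(x)-Z_q^{q,b}|^2\to0$. All estimates were uniform in $x$ and $u_0$.
\end{proof}

We next analyze the blow-up. For a function $h$, write $h_q(b)\coloneqq\int h\ds\mu_{q,b}$.

\begin{proposition}\label{prop:blowup}
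As $q\uparrow1$, we have $(1-q)H_q(b)\to b^2+c^2$ locally uniformly in $b$. There is a probability measure $\nu$, not a point mass, such that $h_q\to\int h\ds\nu$ locally uniformly for every bounded Lipschitz function $h$. Moreover $\int g\ds\nu=c^2$.
\end{proposition}

\begin{proof}
\emph{Step 1: bounds uniform in $q$.} We combine Proposition~\ref{prop:sub} for $u_0\equiv b$ with \eqref{eq:weakL1}. This gives
\begin{equation}\label{eq:mu-tail}
\mu_{q,b}(\{|z|>R\})\le C_\sigma(1+|b|)/R\qquad\text{for all }q<1.
\end{equation}
Thus $|h|\le C\br b^\theta$ implies $|h_q|\le C\br b^\theta$, uniformly in $q$.

By It\^o's formula, $H_{q-s}(Z_s^{q,b})$ is a martingale. Hence $\E\sigma^2(Z_q^{q,b})=H_q(b)$ and $\E(Z_q^{q,b})^2=b^2+qH_q(b)$. Subtracting, we find
\[
G_q(b)\coloneqq(1-q)H_q(b)=b^2+g_q(b),\qquad|g_q(b)|\le C\br b^\theta.
\]
Fix $\vartheta\in(\theta,1)$ and let $V\coloneqq\br b^\vartheta$. The last display implies that $\frac12G_qV''\le C-C^{-1}V$, uniformly in $q$. It\^o's formula then yields
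\begin{equation}\label{eq:Lyapunov}
\E\br{Z_s^{q,b}}^\vartheta\le C\br b^\vartheta\qquad\text{for all }0\le s\le q<1.
\end{equation}
For $q'\le q$, the Markov property gives $h_q(b)=\E h_{q'}(Z^{q,b}_{q-q'})$. Together with \eqref{eq:Lyapunov}, this has the following consequence.
\begin{itemize}
\item[$(*)$] If $|h|\le C\br b^\theta$ and $h_q$ converges locally uniformly to a constant along some sequence $q_n\uparrow1$, then it converges locally uniformly to that constant as $q\uparrow1$.
\end{itemize}

\emph{Step 2: convergence of the profile.} We use the logarithmic time $\tau\coloneqq-\log(1-q)$, and in this step we write $\mathsf g\coloneqq g_q$. The flow becomes
\begin{equation}\label{eq:logflow}
\partial_\tau\mathsf g=\frac12G\,\mathsf g'',\qquad\text{that is,}\qquad\partial_\tau\log G=\frac12\mathsf g''.
\end{equation}
For $|\lambda|\ge1$, the function $z\mapsto|\lambda|^{-\theta}\mathsf g(\lambda z)$ is bounded on $[1/2,2]$ and solves a linear heat equation with coefficient $\frac12\lambda^{-2}G(\lambda z)$. For $\tau$ in a compact subset of $(0,\infty)$, this coefficient is bounded above and below and is Lipschitz in $(\tau,z)$, uniformly in $\lambda$. On such time intervals, interior Schauder estimates give $|\mathsf g'|\le C\br b^{\theta-1}$ and $|\mathsf g''|\le C\br b^{\theta-2}$. These bounds justify the differentiations and integrations by parts below.

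Let $\Psi(z)\coloneqq\arctan(z-1)$ and
\[
\mathcal E(\tau)\coloneqq\int_\R\int_1^{\mathsf g(b)}\frac{\Psi(z)}{b^2+z}\ds z\ds b.
\]
The inner integral lies between $0$ and $\frac\pi2|\log(G(b)/(b^2+1))|$, so $0\le\mathcal E<\infty$. By \eqref{eq:logflow},
\[
\mathcal E'(\tau)=\frac12\int_\R\Psi(\mathsf g)\,\mathsf g''\ds b=-\frac12\int_\R\Psi'(\mathsf g)(\mathsf g')^2\ds b.
\]
The last integral must tend to zero along some sequence $\tau_n\to\infty$. Since $\mathsf g$ is locally bounded uniformly in $\tau$, it converges locally uniformly to a constant along a subsequence. This constant is nonnegative because $G(0)>0$, and we call it $c_0^2$, with $c_0\ge0$. By $(*)$, $g_q\to c_0^2$ locally uniformly as $q\uparrow1$.

\emph{Step 3: identification of the constant.} Let
\[
I\coloneqq\int_\R\log\frac{G_q(b)}{b^2}\ds b.
\]
By \eqref{eq:logflow} and the decay of $g_q'$, this integral is constant for $q>0$. By dominated convergence it is continuous at $q=0$. Hence $I=2\int\log(\sigma(b)/|b|)\ds b$ for all $q$. If $c_0>0$, dominated convergence as $q\uparrow1$ gives
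\[
I=\int_\R\log(1+c_0^2/b^2)\ds b=2\pi c_0.
\]
If $c_0=0$, the integrand tends to zero for $b\ne0$, and it is bounded above by the integrable function $\log(1+C\br b^\theta/b^2)$. Fatou's lemma then gives $I\le0$. In both cases, $c_0=\max\{0,I/2\pi\}=c$.

\emph{Step 4: the entrance law.} Let $h$ be bounded and Lipschitz. Solutions of \eqref{eq:Z} with the same noise are ordered martingales, so $\Lip h_q\le\Lip h$. Fix $S>0$ and run \eqref{eq:Z} for its first $S$ units of logarithmic time. In this parametrization its coefficient is $\sqrt G$. As $q\uparrow1$, this coefficient converges locally uniformly to the Lipschitz function $\sqrt{b^2+c^2}$, with uniformly linear growth. The endpoint therefore converges in law to $\bar Z_S^b$, where
\[
\dn\bar Z^b_s=\bar Z^b_s\ds\mathsf B_s+c\ds\mathsf B'_s,\qquad\bar Z_0^b=b,
\]
and $\mathsf B,\mathsf B'$ are independent Brownian motions. Since $\bar Z_S^b-\bar Z^0_S=be^{\mathsf B_S-S/2}$, the Markov property gives
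\[
\limsup_{q\uparrow1}|h_q(b)-h_q(0)|\le\E\min\big\{2\sup|h|,\ |b|e^{\mathsf B_S-S/2}\Lip h\big\}.
\]
The right side vanishes as $S\to\infty$. So $h_q$ converges locally uniformly to a constant along a sequence, and hence as $q\uparrow1$ by $(*)$. By \eqref{eq:mu-tail}, these constants define a probability measure $\nu$, and $\int g\ds\nu=\lim_qg_q(0)=c^2$.

Finally, \eqref{eq:Lyapunov} and the Markov property exhibit $\nu$ as a mixture of the laws $\mu_{1/2,b}$. Each of these has variance $H_{1/2}(b)/2>0$, so $\nu$ is not a point mass.
\end{proof}

\section{Concentration}

We now return to arbitrary times and show that the solution is locally in equilibrium.

\begin{proposition}\label{prop:equilibrium}
Fix bounded Lipschitz functions $h^1,\dots,h^n$ and $\eta>0$. There is $q\in(0,1)$ such that the following holds for all small $\eps$, with $T=\sT(q)$. If $t\ge2T$ and the points $x_1,\dots,x_n$ have mutual distances at least $\sqrt T/\eps$, then
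\[
\E\bigg|\E\Big[\prod_jh^j\big(u_t(x_j)\big)\Bigm|\F_{t-T}\Big]-\prod_j\int h^j\ds\nu\bigg|\le\eta.
\]
\end{proposition}

\begin{proof}
Write $s\coloneqq t-T$. By \eqref{eq:weakL1}, the variables $P_Tu_s(x_j)$ are tight, uniformly in all parameters including $q$. By Proposition~\ref{prop:blowup}, we can therefore fix $q$ such that
\[
\E\Big|\prod_jh^j_q\big(P_Tu_s(x_j)\big)-\prod_j\int h^j\ds\nu\Big|\le\frac\eta3.
\]

Let $\tilde u$ solve the equation after time $s$, starting from the truncation of $u_s$ to $[-N,N]$. Then $|u_s-\tilde u_s|\le u_s^2/N$. By Lemma~\ref{lem:basic}(i), both
\[
\E\big[|u_t-\tilde u_t|(x_j)\bigm|\F_s\big]\qquad\text{and}\qquad|P_Tu_s-P_T\tilde u_s|(x_j)
\]
are at most $P_T(u_s^2)(x_j)/N$. Since $s\ge T$, \eqref{eq:localL2} gives $\E\min\{1,P_T(u_s^2)(x_j)/N\}\le CN^{-1/2}$. We may thus fix $N$ so that replacing $u$ by $\tilde u$, both in the conditional expectation and in the product of the $h^j_q$, costs at most $\eta/3$.

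Given $\F_s$, the field $\tilde u$ solves \eqref{eq:lattice} with deterministic data bounded by $N$. By Lemma~\ref{lem:basic}(iii) with $R=\sqrt T/(3\eps)$, the conditional expectation of $\prod_jh^j(\tilde u_t(x_j))$ factorizes up to an error $O(\eps^2)$. By Proposition~\ref{prop:sub}, the $j$th factor is $h^j_q(P_T\tilde u_s(x_j))+o(1)$. Both errors are uniform, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pointwise}]
The statements about $\nu$ are contained in Proposition~\ref{prop:blowup}. For fixed $q<1$, \eqref{eq:scales} gives $\rho\eps^{-2}\sT(q)\to0$. So Proposition~\ref{prop:equilibrium} applies to the points with the latest time coordinate, and for small $\rho$ the values at all earlier times are measurable with respect to the conditioning. We conclude by induction on the number of distinct times.
\end{proof}

The error term in Proposition~\ref{prop:duality} is an average of $g\circ u$ with weights $f^2$. The next lemma shows that such an average concentrates when the weights are spread out.

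\begin{lemma}\label{lem:average}
For each $\eta>0$ there are $q\in(0,1)$ and $C_\eta<\infty$ such that the following holds for all small $\eps$, with $T=\sT(q)$. For all $t\ge2T$, $\alpha\in(2,4]$, and $\varphi\in\ell^2$,
\[
\E\big|\br{g\circ u_t-c^2,\varphi^2}\big|\le\eta\|\varphi\|_2^2+C_\eta(\eps^{-2}T)^{1-2/\alpha}\|\varphi\|_\alpha^2.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:weakL1}, the variables $g(u_t(x))$ are uniformly integrable. Since $\int g\ds\nu=c^2$, there is a bounded Lipschitz $h$ with $\int h\ds\nu=0$ such that $\E|(g-c^2-h)(u_t(x))|\le\eta/2$ for all $t$, $x$, and $\eps$. By Proposition~\ref{prop:equilibrium}, we can choose $q$ so that $|\E[h(u_t(x))h(u_t(y))]|\le\eta^2/4$ whenever $t\ge2T$ and $|x-y|\ge R\coloneqq\sqrt T/\eps$. Hence
\[
\|\br{h\circ u_t,\varphi^2}\|_{L^2}\le\frac\eta2\|\varphi\|_2^2+C_\eta\Big(\sum_{|x-y|<R}\varphi(x)^2\varphi(y)^2\Big)^{1/2}.
\]
Partition $\Z^2$ into boxes $\Box$ of side $\lceil R\rceil$, and let $s_\Box\coloneqq\sum_{x\in\Box}\varphi(x)^2$. The last square root is at most
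\[
C\Big(\sum_\Box s_\Box^2\Big)^{1/2}\le C\Big(\sum_\Box s_\Box^{\alpha/2}\Big)^{2/\alpha}\le CR^{2-4/\alpha}\|\varphi\|_\alpha^2,
\]
where we used $\alpha\le4$ and then H\"older's inequality in each box.
\end{proof}

The dual process does spread out over subcritical times, from any initial state.

\begin{lemma}\label{lem:spread}
Fix $q'\in(0,1)$ and $\alpha\in(2,4]$ with $(\alpha-1)q'<1$, and let $S=\sT(q')$. For all deterministic $f_0\in\ell^1$ and $0<r\le S$,
\begin{equation}\label{eq:dual-L2}
\E Q_S\le C\min\big\{\|f_0\|_1^2,\ \eps^2S\|f_0\|_2^2\big\},\qquad\E\|f_r\|_2^2\le\frac{C\|f_0\|_1^2}r,
\end{equation}
and
\begin{equation}\label{eq:spread}
\eps^2\int_{S/2}^S\E\|f_r\|_\alpha^2\ds r\le CS^{-(1-2/\alpha)}\,\E Q_S.
\end{equation}
\end{lemma}

\begin{proof}
Let $n(r)\coloneqq\|P_rf_0\|_2^2$. This function is nonincreasing and is bounded by both $\|f_0\|_2^2$ and $\eps^{-2}k(r)\|f_0\|_1^2$. The It\^o isometry gives $\E\|f_r\|_2^2=\sum_{j\ge0}(k^{*j}*n)(r)$. Together with \eqref{eq:renewal}, this proves \eqref{eq:dual-L2}. It also shows that $\eps^2\int_0^Sn\le\E Q_S$.

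Now let $m_r(x)\coloneqq\|f_r(x)\|_{L^\alpha}^2$. By Jensen's inequality, $\E\|f_r\|_\alpha^2\le\|m_r\|_{\alpha/2}$. Applying \eqref{eq:Ito-moment} and iterating, we get
\[
m_r\le\sum_{j\ge0}(\alpha-1)^j\int_{r_1+\dots+r_j\le r}k(r_1)\cdots k(r_j)\;\pi_{r_1}*\dots*\pi_{r_j}*(P_{r_0}f_0)^2\ds r_1\cdots\dn r_j,
\]
where $r_0\coloneqq r-r_1-\dots-r_j$. If $r\ge S/2$, then one of $r_0,\dots,r_j$ is at least $S/(2j+2)$. For that index we use the appropriate one of the bounds
\[
\|\pi_{r_i}\|_{\alpha/2}\le Cr_i^{-(1-2/\alpha)},\qquad\|P_{r_0}f_0\|_\alpha^2\le Cr_0^{-(1-2/\alpha)}n(r_0/2).
\]
The other kernels $\pi_{r_i}$ have mass one. By Young's inequality, the spatial convolution in the integrand has $\ell^{\alpha/2}$ norm at most $C(j+1)S^{-(1-2/\alpha)}n(r_0/2)$. Therefore
\[
\int_{S/2}^S\|m_r\|_{\alpha/2}\ds r\le CS^{-(1-2/\alpha)}\sum_{j\ge0}(j+1)[(\alpha-1)q']^j\int_0^Sn(r)\ds r,
\]
which proves \eqref{eq:spread}.
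\end{proof}

For the rest of the paper, we fix $\phi\in C_{\mathrm c}^\infty(\R^2)$ and let $f_0(x)$ be the integral of $\phi$ over the cell $\sqrt\rho\,(x+[0,1)^2)$. Then $\br{u_{t/\rho},f_0}=\int u^\rho_t\phi$, and
\begin{equation}\label{eq:f0}
\|f_0\|_1\to\|\phi\|_{L^1},\qquad\|f_0\|_2^2\le C\rho,\qquad\|\Delta f_0\|_1\le C\rho.
\end{equation}

\begin{proposition}\label{prop:error}
For fixed $0<\delta\le t$ and $\kappa>0$,
\begin{equation}\label{eq:error}
\lim_{\rho\to0}\ \eps^2\int_0^{\delta/\rho}\E\Big[e^{-\kappa^2Q_r/2}\big|\br{g\circ u_{t/\rho-r}-c^2,f_r^2}\big|\Big]\ds r=0.
\end{equation}
\end{proposition}

\begin{proof}
Fix $\eta>0$ and $N>\|\phi\|_{L^1}$. Take $q$ and $T$ from Lemma~\ref{lem:average}. Fix $q'\in(q,1)$, take $\alpha$ and $S$ as in Lemma~\ref{lem:spread}, and let $\zeta$ be the stopping time in Lemma~\ref{lem:mass}. By \eqref{eq:scales}, we have $\eps^{-2}T/S\to0$ and $\rho S\to0$.

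By independence and \eqref{eq:weakL1}, the conditional expectation of the absolute value in \eqref{eq:error}, given $f$, is at most $C_1\|f_r\|_2^2$. Here $C_1$ depends only on $\sigma$ and $L$. We use this bound on three ranges of $r$.
\begin{itemize}
\item The range $r\ge\zeta$ contributes at most $2C_1\kappa^{-2}\,\P(\zeta<\infty)\le2C_1\kappa^{-2}\|\phi\|_{L^1}/N$.
\item The range $r\le S/2$ contributes at most $C_1\E Q_S\le C\eps^2\rho S=o(1)$.
\item The range $\delta/\rho-2T\le r<\zeta$ contributes at most $C\eps^2N^2T/S=o(1)$. To see this, condition on $f$ at time $\delta/\rho-S$ and use the second bound in \eqref{eq:dual-L2}.
\end{itemize}
For the remaining $r$ we have $t/\rho-r\ge2T$, so Lemma~\ref{lem:average} applies conditionally on $f$. These times contribute at most
\begin{equation}\label{eq:bulk}
2\eta\kappa^{-2}+C_\eta(\eps^{-2}T)^{1-2/\alpha}\,\eps^2\int_{S/2}^\infty\E\big[\|f_r\|_\alpha^2\mathbf 1_{r<\zeta}\big]\ds r.
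\end{equation}
Let $s_j\coloneqq jS/2$. We split the last integral into the intervals $[s_{j+1},s_{j+2}]$ with $j\ge0$. On the $j$th interval, we condition at time $s_j$ and apply \eqref{eq:spread}. This gives
\begin{align*}
\eps^2\int_{S/2}^\infty\E\big[\|f_r\|_\alpha^2\mathbf 1_{r<\zeta}\big]\ds r&\le CS^{-(1-2/\alpha)}\sum_{j\ge0}\E\big[(Q_{s_{j+2}}-Q_{s_j})\mathbf 1_{s_j<\zeta}\big]\\
&\le CS^{-(1-2/\alpha)}\,\E Q_{\zeta+S}.
\end{align*}
By Lemma~\ref{lem:mass}, the strong Markov property, and \eqref{eq:dual-L2}, we have $\E Q_{\zeta+S}\le CN^2$. So the second term in \eqref{eq:bulk} vanishes as $\rho\to0$. We finish by letting $\eta\to0$ and $N\to\infty$.
\end{proof}

\section{The martingale argument}

Fix $0<\delta\le t$ and $\kappa>0$. Let $F$ be $\F_{(t-\delta)/\rho}$-measurable with $|F|\le1$; it may depend on $\rho$. In Proposition~\ref{prop:duality}, we write $g-\kappa^2=(g-c^2)+(c^2-\kappa^2)$. The first part is controlled by Proposition~\ref{prop:error} and the second by \eqref{eq:clock}. Therefore
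\begin{equation}\label{eq:approx-duality}
\limsup_{\rho\to0}\Big|\E\big[Fe^{i\int u_t^\rho\phi}\big]-\E\big[Fe^{i\br{u_{(t-\delta)/\rho},f_{\delta/\rho}}-\kappa^2Q_{\delta/\rho}/2}\big]\Big|\le\frac{|\kappa^2-c^2|}\kappa\|\phi\|_{L^1}.
\end{equation}
The right side vanishes as $\kappa\downarrow c$, even when $c=0$.

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Tightness follows from \eqref{eq:weakL1}. Proposition~\ref{prop:duality} also applies to $v^\rho$, for which $g\equiv c^2$, so \eqref{eq:approx-duality} holds for $v^\rho$ too. With $F=1$ and $\delta=t$, the second expectation in \eqref{eq:approx-duality} is the same for $u^\rho$ and $v^\rho$. Now let $\kappa\downarrow c$.
\end{proof}

To prove Theorem~\ref{thm:main}, it remains to show that the dual process dies out. For discrete-time polymers, much sharper results are known \cite{BCT25}. We give a short proof for \eqref{eq:dual}. It uses the multilinear statistic of Berger and Lacoin \cite{BL17} to distinguish the noise from its size-biased version.

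\begin{proposition}\label{prop:extinction}
If $\beta_0>1$, then $\|f_{\delta/\rho}\|_1\to0$ in probability for each fixed $\delta>0$.
\end{proposition}

\begin{proof}
By domination and linearity, we may assume that $f_0$ is a probability vector supported in $\{|x|\le C\rho^{-1/2}\}$. Let $t_0\coloneqq\delta/\rho$, and let $\hat\P$ have density $\|f_{t_0}\|_1$ with respect to $\P$. By the Feynman--Kac and Cameron--Martin formulas, under $\hat\P$ we can write
\[
\tilde B_s(x)=B'_s(x)+\eps\int_0^s\mathbf 1_{X_r=x}\ds r\qquad\text{for }s\le t_0.
\]
Here $B'$ is a copy of $B$, and $X$ is an independent random walk with initial law $f_0$. Every event $E$ satisfies $\E\min\{\|f_{t_0}\|_1,1\}\le\P(E)+\hat\P(E^{\mathrm c})$. It thus suffices to find a functional of $\tilde B$ that tends in probability to $0$ under $\P$ and to $1$ under $\hat\P$.

Fix $q\in(1,\beta_0^2)$ and let $T=\sT(q)$. By \eqref{eq:scales}, $\rho T$ is smaller than every power of $\eps$. Let $\bar p_r(x)\coloneqq p_r(x)\mathbf 1_{|x|\le\sqrt T}$. By \eqref{eq:kernel} and Chebyshev's inequality,
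\[
\lambda\coloneqq\eps^2\int_0^T\|\bar p_r\|_2^2\ds r\in[q-C\eps^2,q].
\]
Let $J$ be the least integer with $\lambda^J\ge\eps^{-4}$, so that $J=O(\log\eps^{-1})$. Define $Y^0\equiv1$ and
\[
Y_s^j(x)\coloneqq\eps\int_{s-T}^s\sum_y\bar p_{s-r}(x-y)Y_r^{j-1}(y)\ds\tilde B_r(y)\qquad\text{for }jT\le s\le t_0.
\]
With $\Lambda\coloneqq\{x:|x|\le(\eps\rho)^{-1/2}\}$, we set
\[
\mathcal X\coloneqq\eps\int_{JT}^{t_0}\sum_{x\in\Lambda}Y_s^J(x)\ds\tilde B_s(x),\qquad m\coloneqq\eps^2(t_0-JT)\lambda^J.
\]
Under $\P$ we have $\E Y_s^j(x)^2=\lambda^j$, so
\begin{equation}\label{eq:null}
\E\mathcal X^2\le\eps^2t_0|\Lambda|\lambda^J\le C\eps m^2.
\end{equation}
Hence $\mathcal X/m\to0$ in $\P$-probability.

Under $\hat\P$, the recursion reads
\begin{equation}\label{eq:tilted}
Y_s^j(x)=\eps\int_{s-T}^s\sum_y\bar p_{s-r}(x-y)Y_r^{j-1}(y)\ds B'_r(y)+\eps^2\int_{s-T}^s\bar p_{s-r}(x-X_r)Y_r^{j-1}(X_r)\ds r.
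\end{equation}
Since $\eps^2\int_0^Tp_r(0)\ds r\le2q$, induction gives $\hat\E[Y_s^j(x)^2\mid X]\le C_0^{2j}$, where $C_0\coloneqq\sqrt q+2q$. Note that $C_0^J$ is bounded by a power of $1/\eps$. We decompose
\begin{equation}\label{eq:X-tilted}
\mathcal X=\eps\int_{JT}^{t_0}\sum_{x\in\Lambda}Y_s^J(x)\ds B'_s(x)+\eps^2\int_{JT}^{t_0}Y_s^J(X_s)\mathbf 1_{X_s\in\Lambda}\ds s.
\end{equation}

The variable $Y_s^J(x)$ equals the same functional of $B'$ unless $x$ lies within distance $J\sqrt T$ of the path $X|_{[s-JT,s]}$. The expected number of such $x$ is at most $CJ^2T$. By \eqref{eq:null}, the first term in \eqref{eq:X-tilted} therefore has second moment at most
\[
\eps^2t_0\big(|\Lambda|\lambda^J+CJ^2TC_0^{2J}\big)=o(m^2).
\]

With probability tending to one, $X$ stays in $\Lambda$ until time $t_0$. So we may drop the indicator in the second term. Let $\xi_s\coloneqq Y_s^J(X_s)$. Taking conditional expectations given $X$ in \eqref{eq:tilted}, and using the independence of the increments of $X$, we find that $\hat\E\xi_s=\lambda^J$. Moreover, $\xi_s$ and $\xi_{s'}$ are uncorrelated when $|s-s'|>JT$. Indeed, they are conditionally independent given $X$, and $\hat\E[\xi_s\mid X]$ depends only on the increments of $X$ in $[s-JT,s]$. Thus $\eps^2\int_{JT}^{t_0}\xi_s\ds s$ has mean $m$ and variance at most $2\eps^4t_0JTC_0^{2J}=o(m^2)$. We conclude that $\mathcal X/m\to1$ in $\hat\P$-probability.
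\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $0\le s<t$, and let $F$ be $\F_{s/\rho}$-measurable with $|F|\le1$. Take $\delta\in(0,t-s)$ and $\kappa>c$. By Proposition~\ref{prop:extinction} and \eqref{eq:weakL1}, the latter applied conditionally on $f$, we have $\br{u_{(t-\delta)/\rho},f_{\delta/\rho}}\to0$ in probability. Since $F$ is independent of $f$, the second expectation in \eqref{eq:approx-duality} equals
\[
\E F\cdot\E e^{-\kappa\|f_{\delta/\rho}\|_1-\kappa^2Q_{\delta/\rho}/2}+o(1),
\]
where we used Proposition~\ref{prop:extinction} once more to insert the mass. By \eqref{eq:f0},
\[
\|f_0\|_1-\|P_{\delta/\rho}f_0\|_1\le\frac\delta{2\rho}\|\Delta f_0\|_1\le C\delta.
\]
Hence \eqref{eq:mass} and \eqref{eq:approx-duality} give
\[
\limsup_{\rho\to0}\Big|\E\big[Fe^{i\int u_t^\rho\phi}\big]-e^{-\kappa\|\phi\|_{L^1}}\E F\Big|\le C\kappa\delta+\frac{\kappa^2-c^2}\kappa\|\phi\|_{L^1}.
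\]
Letting $\delta\downarrow0$ and $\kappa\downarrow c$, we obtain
\begin{equation}\label{eq:final}
\E\big[Fe^{i\int u_t^\rho\phi}\big]-e^{-c\|\phi\|_{L^1}}\,\E F\to0\qquad\text{as }\rho\to0.
\end{equation}

Now let $\psi\in L^2(\R_+\times\R^2)$ vanish for times near $t_1,\dots,t_n$. The part of $\int\psi\ds W$ after time $t_n$ is independent of $\F_{t_n/\rho}$. Its earlier part, along with the fields at times $t_1,\dots,t_{n-1}$, can be placed in $F$. By \eqref{eq:final} and induction on $n$,
\[
\E\exp\Big(i\int\psi\ds W+i\sum_{j=1}^n\int u^\rho_{t_j}\phi_j\Big)\to\exp\Big(-\frac12\|\psi\|_{L^2}^2-c\sum_{j=1}^n\|\phi_j\|_{L^1}\Big).
\]
Such $\psi$ are dense in $L^2$, and the left side is $1$-Lipschitz in $\psi$. So the limit holds for every $\psi\in L^2$, and L\'evy's continuity theorem completes the proof.
\end{proof}

\end{document}
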